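\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\one}{\mathbf 1}

\title[Dihedral Rigidity by Step Potentials]
{Dihedral Rigidity for Convex Polytopes by Step Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Gromov's dihedral rigidity conjecture for convex polytopes, using a Dirac operator on \(\R^n\) with one step potential for each face. The polytope is not smoothed, and no boundary value problem is solved.
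\end{abstract}

\maketitle

\section{Introduction}

Consider a Riemannian metric on a compact convex polytope with nonnegative scalar curvature, mean convex faces, and interior dihedral angles bounded above by the Euclidean ones. Gromov~\cite{Gromov} conjectured that such a metric must be flat.

Li~\cite{Li,LiPrism} treated certain cones and prisms by variational methods. Wang, Xie, and Yu~\cite{WangXieYu,WangXieYuThree} and Wang and Xie~\cite{WangXie} approached the general case through index theory on manifolds with polyhedral boundary. Brendle~\cite{Brendle} instead solved a Dirac boundary value problem on smooth domains exhausting the polytope, which settled the case of matching angles. Brendle and Wang~\cite{BrendleWang} handled acute angles in this way, and Bi~\cite{Bi} recently extended the smoothing method to the full conjecture.

Here we prove Bi's theorem by a shorter route. We replace the boundary condition by a large potential outside the polytope and work on all of \(\R^n\). This removes the construction of smooth domains, the analysis of their normals and curvature near the edges, and the uniform trace estimates on their boundaries. The only index to be computed is that of the harmonic oscillator, and even and odd dimensions are treated together.

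Several ingredients come from earlier work. That a large exterior mass imposes a boundary condition on a Dirac operator is known as the infinite mass limit~\cite{BerryMondragon,ALMR}; see~\cite{Pankrashkin} for nonsmooth convex domains. Dirac operators with potentials go back to Callias~\cite{Callias} and Witten~\cite{Witten}, and are used in scalar curvature comparison by Cecchini and Zeidler~\cite{CecchiniZeidler}, among others. The idea of slowly contracting the Euclidean normals toward the radial direction near faces of codimension at least three is Bi's. A perturbation that makes the angle comparison strict also appears in~\cite{WangXieYuThree}. The final step, from a parallel section to rigidity, follows~\cite{Brendle,Bi}. What we add is a potential that is a sum over the faces, and the estimate for it in Proposition~\ref{prop:estimate}.

We use the notation of~\cite{Bi}. Norms and inner products of vectors are Euclidean unless they carry the subscript \(g\). Let
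\[
P=\bigcap_{a=1}^m\{u_a\leq0\}\subset\R^n
\]
be a compact polytope with nonempty interior \(P^\circ\), where the \(u_a\) are affine, their Euclidean gradients \(N_a\) are unit vectors, and no inequality is redundant. Its faces of codimension one are \(F_a=P\cap\{u_a=0\}\). Given a smooth metric \(g\) near \(P\), with scalar curvature \(R_g\), set
\[
\nu_a=\frac{\nabla^gu_a}{|du_a|_g},\qquad H_a=\operatorname{div}_g\nu_a .
\]
On \(F_a\), these are the outward unit normal and the mean curvature. Along a face \(F_a\cap F_b\) of codimension two, the exterior dihedral angles of the two metrics are
\[
\alpha_{ab}=\arccos\langle N_a,N_b\rangle,\qquad
\alpha_{ab}^g=\arccos\langle\nu_a,\nu_b\rangle_g .
\]

\begin{theorem}\label{thm:main}
Let \(n\geq3\). Assume \(R_g\geq0\) on \(P\), \(H_a\geq0\) on \(F_a\) for all \(a\), and \(\alpha_{ab}^g\geq\alpha_{ab}\) on all faces of codimension two. Then \(g\) is flat on \(P\), the faces \(F_a\) are totally geodesic, and
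\[
\langle\nu_a,\nu_b\rangle_g=\langle N_a,N_b\rangle
\]
at every point of every nonempty intersection \(F_a\cap F_b\).
\end{theorem}

To first approximation, our potential is \(\lambda\sum_a\one_{\{u_a\geq0\}}N_a\) with \(\lambda\) large. In the resulting energy identity, the terms of order \(\lambda\) are handled by one integration by parts on each half-space \(\{u_a\geq0\}\). Different faces interact only in the term of order \(\lambda^2\), whose coefficient is
\[
\Bigl|\sum_aN_a\Bigr|^2-\Bigl|\sum_a\nu_a\Bigr|_g^2
=\sum_{a\neq b}\bigl(\langle N_a,N_b\rangle-\langle\nu_a,\nu_b\rangle_g\bigr),
\]
where the sums run over the half-spaces containing the given point. The angle hypothesis says exactly that each summand is nonnegative along the corresponding face of codimension two. In Section~\ref{sec:normals} we perturb the \(N_a\) so that the summands are nonnegative everywhere, at a cost that Hardy's inequality controls. Section~\ref{sec:proof} contains the Dirac operator argument.

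\section{Approximate normals on half-spaces}\label{sec:normals}

From now on the hypotheses of Theorem~\ref{thm:main} are in force. After a translation and a dilation of the coordinates, \(0\in P^\circ\) and \(P\) has Euclidean diameter less than \(1/2\). Keeping \(g\) unchanged near \(P\), extend it to a smooth metric on \(\R^n\) that is Euclidean outside a compact set. Then \(\nu_a\) and \(H_a\) are defined on \(\R^n\). No curvature condition is imposed outside \(P\). Unless stated otherwise, integrals are taken with respect to \(g\), and constants \(C\) depend only on \(P\) and \(g\).

Let \(\Omega_a=\{u_a\geq0\}\) and \(\delta=\min_a(-u_a(0))>0\). These half-spaces cover \(\R^n\setminus P\), and
\begin{equation}\label{eq:halfspace}
P\cap\Omega_a=F_a,\qquad \langle N_a,x\rangle\geq\delta\quad(x\in\Omega_a).
\end{equation}
Let \(e_1,\dots,e_n\) be the \(g\)-orthonormal frame obtained from the standard basis \(E_1,\dots,E_n\) by the Gram--Schmidt process. For an \(\R^n\)-valued map \(\xi\), write \(\|d\xi\|=\sum_j|d\xi(e_j)|\).

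\subsection{Two elementary estimates}

Let \(\mathcal G\) be the set of nonempty faces of \(P\) of codimension at least three; it contains the vertices. For \(G\in\mathcal G\), let \(r_G\) be the Euclidean distance to the affine hull of \(G\), and put
\[
W=\sum_{G\in\mathcal G}r_G^{-2}.
\]
This function is finite almost everywhere on \(P\) and on each \(F_a\).

\begin{lemma}\label{lem:hardy}
Every \(v\in W^{1,2}(P)\) satisfies \(\int_PWv^2\leq C\int_P(|dv|^2+v^2)\).
\end{lemma}

\begin{proof}
Since \(P\) is a Lipschitz domain, there is a bounded extension operator \(W^{1,2}(P)\to W^{1,2}(\R^n)\). For each \(G\), apply Hardy's inequality
\[
\int_{\R^\ell}\frac{v^2}{|y|^2}\,dy\leq\frac4{(\ell-2)^2}\int_{\R^\ell}|dv|^2\,dy\qquad(\ell\geq3)
\]
to the extension on the slices perpendicular to \(G\), and integrate over the slices.
\end{proof}

The second estimate is a variant of~\cite[Lemma~2.8]{Bi}. For unit vectors \(q,N\) with \(z=\langle N,q\rangle>0\), and for \(t\in[0,1]\), define
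\[
\Gamma(q,N,t)=t(N-zq)+\sqrt{1-t^2+t^2z^2}\;q .
\]
This is a unit vector depending smoothly on \((q,N,t)\). It equals \(q\) for \(t=0\) and \(N\) for \(t=1\).

\begin{lemma}\label{lem:contraction}
If \(\langle N,q\rangle>0\) and \(\langle N',q\rangle>0\), then
\[
\langle\Gamma(q,N,t),q\rangle\geq\langle N,q\rangle,\qquad
|\Gamma(q,N,t)-\Gamma(q,N',t)|\leq t|N-N'|.
\]
\end{lemma}

\begin{proof}
On \((0,1]\), the function \(h(z)=\sqrt{1-t^2+t^2z^2}\) satisfies \(h(z)\geq z\), which is the first claim. It follows that \(0\leq h'(z)=t^2z/h(z)\leq t\). So \(\Gamma(q,\cdot,t)\) is \(t\)-Lipschitz in the component along \(q\), and it multiplies the component orthogonal to \(q\) by \(t\).
\end{proof}

\subsection{The maps \texorpdfstring{\(\eta_a\)}{eta\_a}}

We now construct the perturbed normals, together with a function \(V\) that dominates the errors they cause.

\begin{proposition}\label{prop:normals}
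For every \(\varepsilon\in(0,1)\) there are smooth maps \(\eta_a:\Omega_a\to\mathbb S^{n-1}\) and a smooth function \(V>0\) on \(\R^n\), constant outside a compact set, such that
\begin{enumerate}
\item[(i)] \(\langle\eta_a,\eta_b\rangle\geq\langle\nu_a,\nu_b\rangle_g\) on \(\Omega_a\cap\Omega_b\), for all \(a,b\);
\item[(ii)] \(\langle\eta_a,x\rangle\geq\delta\) and \(\|d\eta_a\|-H_a\leq\delta V\) on \(\Omega_a\);
\item[(iii)] \(\|d(Vx)\|\leq C\varepsilon W\) on \(P\), and \(|\eta_a-N_a|\leq C\varepsilon W\) on \(F_a\).
\end{enumerate}
The constant \(C\) does not depend on \(\varepsilon\).
\end{proposition}

\begin{proof}
For \(a\neq b\), irredundancy gives \(N_a\neq N_b\), and so \(\nu_a\neq\nu_b\) at every point. Choose \(\rho\in(0,1/2)\) with \(2\rho^\varepsilon<|\nu_a-\nu_b|_g\) on \(P\) for all \(a\neq b\). Define smooth positive functions on \(\R^n\) by
\[
s_G=(r_G^2+\rho^2)^{1/2},\qquad
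\sigma=\prod_{G\in\mathcal G}s_G^{\,\varepsilon},\qquad
w=\sum_{G\in\mathcal G}s_G^{-1}.
\]
On \(P\) we have \(s_G<1\) and \(|ds_G|\leq1\). Consequently, on \(P\),
\begin{equation}\label{eq:sigma}
0<1-\sigma\leq-\log\sigma\leq\varepsilon w,\qquad
|d\sigma|\leq\varepsilon w,\qquad w+|dw|\leq2W.
\end{equation}

We claim that, for \(a\neq b\),
\begin{equation}\label{eq:strict}
\sigma|N_a-N_b|<|\nu_a-\nu_b|_g
\end{equation}
on \(F_a\cap F_b\). If this face has codimension two, the angle hypothesis gives \(|N_a-N_b|\leq|\nu_a-\nu_b|_g\), and \(\sigma<1\). Otherwise, if nonempty, it belongs to \(\mathcal G\). Then \(\sigma\leq\rho^\varepsilon\) on it, and \eqref{eq:strict} follows from the choice of \(\rho\).

By \eqref{eq:halfspace}, the closed subset of \(\Omega_a\cap\Omega_b\) where \eqref{eq:strict} fails is disjoint from \(P\). Hence \(P\) has an open neighborhood \(U\) such that \(\sigma<1\) on \(U\) and \eqref{eq:strict} holds on \(U\cap\Omega_a\cap\Omega_b\) for all \(a\neq b\). Take \(\zeta\in C_c^\infty(U,[0,1])\) equal to \(1\) near \(P\), and set
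\[
\eta_a=\Gamma(q,N_a,\zeta\sigma)\quad\text{on }\Omega_a,\qquad q(x)=\frac x{|x|}.
\]
This is well defined by \eqref{eq:halfspace}. Lemma~\ref{lem:contraction} gives \(\langle\eta_a,x\rangle\geq\langle N_a,x\rangle\geq\delta\) on \(\Omega_a\), and
\[
|\eta_a-\eta_b|\leq\zeta\sigma|N_a-N_b|\leq|\nu_a-\nu_b|_g\qquad\text{on }\Omega_a\cap\Omega_b .
\]
All four vectors \(\eta_a,\eta_b,\nu_a,\nu_b\) have unit length, so (i) follows.

On \(F_a\) we have \(\langle N_a,q\rangle\geq\delta\) and \(|dq|\leq C\). Since \(\Gamma(q,N_a,1)=N_a\) for every \(q\), on the compact set \(\{\langle N_a,q\rangle\geq\delta,\ 0\leq t\leq1\}\) we have
\[
|\Gamma-N_a|+|\partial_q\Gamma|\leq C(1-t),\qquad|\partial_t\Gamma|\leq C.
\]
The chain rule and \eqref{eq:sigma} now yield a constant \(C_1>0\), independent of \(\varepsilon\), with
\begin{equation}\label{eq:eta}
|\eta_a-N_a|+\|d\eta_a\|\leq C_1\varepsilon w\qquad\text{on }F_a .
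\end{equation}

It remains to choose \(V\). Put \(V_0=2C_1\varepsilon w/\delta\). As \(H_a\geq0\) on \(F_a\), the strict inequality \(\|d\eta_a\|-H_a<\delta V_0\) holds on \(F_a\). As before, it then holds on \(U'\cap\Omega_a\) for all \(a\), where \(U'\) is an open neighborhood of \(P\). Outside a compact set, \(\eta_a=q\) and \(H_a=0\). So there is a constant \(k>0\), depending on \(\varepsilon\), with \(\|d\eta_a\|-H_a\leq\delta k\) on \(\Omega_a\) for all \(a\). Take \(\zeta'\in C_c^\infty(U',[0,1])\) equal to \(1\) near \(P\), and let
\[
V=\zeta'V_0+(1-\zeta')k .
\]
Then (ii) holds. Since \(V=V_0\) near \(P\), (iii) follows from \eqref{eq:sigma} and \eqref{eq:eta}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The Dirac operator}

Let \(\Cl=\Cl^{\mathrm{ev}}\oplus\Cl^{\mathrm{odd}}\) be the real Clifford algebra of \(\R^n\), with \(v^2=-|v|^2\) for \(v\in\R^n\). Give it the inner product in which the monomials \(E_{i_1}\cdots E_{i_p}\), \(i_1<\dots<i_p\), are orthonormal. Left and right multiplication by a vector \(v\) are skew-symmetric and multiply norms by \(|v|\).

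We work with the Clifford-linear spinor bundle of \((\R^n,g)\), trivialized by the frame \(e_1,\dots,e_n\). Its sections are maps \(A:\R^n\to\Cl\). A tangent vector \(Y\) acts by left multiplication with \(c(Y)=\sum_j\langle Y,e_j\rangle_gE_j\). The spin connection and the Dirac operator are
\[
\nabla A=dA+\theta A,\qquad
\theta=\frac14\sum_{i,j}\langle\nabla^ge_i,e_j\rangle_gE_iE_j,\qquad
DA=\sum_jc(e_j)\nabla_{e_j}A .
\]
The connection is metric, is compatible with \(c\), and commutes with right multiplication by constants. For compactly supported \(A\), the Schr\"odinger--Lichnerowicz formula reads
\begin{equation}\label{eq:lichnerowicz}
\int_{\R^n}|DA|^2=\int_{\R^n}\Bigl(|\nabla A|^2+\frac14R_g|A|^2\Bigr).
\end{equation}
See~\cite[Chapter~II, \S\S4, 7, 8]{LawsonMichelsohn} for these facts. Our potentials act by multiplication on the right.

\begin{lemma}\label{lem:parts}
Let \(A\in C_c^\infty(\R^n,\Cl)\). For smooth maps \(\xi:\R^n\to\R^n\) and \(\eta:\Omega_a\to\mathbb S^{n-1}\),
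\begin{equation}\label{eq:parts-space}
2\int_{\R^n}\langle DA,A\xi\rangle\geq-\int_{\R^n}\|d\xi\|\,|A|^2
\end{equation}
and
\begin{multline}\label{eq:parts-half}
2\int_{\Omega_a}\bigl(\langle DA,A\eta\rangle-\langle\nabla_{\nu_a}A,A\rangle\bigr)\\
\geq\frac12\int_{\partial\Omega_a}|c(\nu_a)A-A\eta|^2+\int_{\Omega_a}\bigl(H_a-\|d\eta\|\bigr)|A|^2 .
\end{multline}
\end{lemma}

\begin{proof}
Define a vector field \(Z_\xi\) by \(\langle Z_\xi,Y\rangle_g=\langle c(Y)A,A\xi\rangle\). By skew-symmetry, \(\langle c(e_j)A,(\nabla_{e_j}A)\xi\rangle=\langle c(e_j)\nabla_{e_j}A,A\xi\rangle\). Therefore
\[
\operatorname{div}_gZ_\xi=2\langle DA,A\xi\rangle+\sum_j\langle c(e_j)A,A\,d\xi(e_j)\rangle
\leq2\langle DA,A\xi\rangle+\|d\xi\|\,|A|^2 .
\]
Integrating gives \eqref{eq:parts-space}. For \eqref{eq:parts-half}, apply the divergence theorem on \(\Omega_a\) to \(Z_\eta-|A|^2\nu_a\). Here
\[
\operatorname{div}_g(|A|^2\nu_a)=2\langle\nabla_{\nu_a}A,A\rangle+H_a|A|^2 ,
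\]
and the outward normal of \(\Omega_a\) is \(-\nu_a\), so the boundary integrand is
\[
|A|^2-\langle c(\nu_a)A,A\eta\rangle=\tfrac12|c(\nu_a)A-A\eta|^2 .\qedhere
\]
\end{proof}

Let \(\mathcal H\) be the completion of \(C_c^\infty(\R^n,\Cl^{\mathrm{ev}})\) in the norm
\[
\|A\|_{\mathcal H}^2=\int_{\R^n}\bigl(|dA|^2+(1+|x|^2)|A|^2\bigr)\,dx .
\]
By Rellich's theorem and the growth of the weight, \(\mathcal H\) embeds compactly in \(L^2\). Recall that a bounded operator with closed range and finite-dimensional kernel has an index in \(\mathbb Z\cup\{-\infty\}\). This class of operators, and the index, are stable under compact perturbations and under perturbations of small norm~\cite[Chapter~IV, \S5]{Kato}.

\begin{proposition}\label{prop:existence}
Let \(\Psi:\R^n\to\R^n\) be measurable, and suppose that \(\Psi-kx\) is bounded for some constant \(k>0\). Then \(DA+A\Psi=0\) has a nonzero solution \(A\in\mathcal H\).
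\end{proposition}

\begin{proof}
We show that \(A\mapsto DA+A\Psi\) has index one as an operator from \(\mathcal H\) to \(L^2(\R^n,\Cl^{\mathrm{odd}})\). Multiplication by \(\Psi-kx\) is compact between these spaces, so it suffices to consider \(TA=DA+kAx\). By \eqref{eq:lichnerowicz} and \eqref{eq:parts-space},
\[
\|A\|_{\mathcal H}\leq C'\bigl(\|TA\|_{L^2}+\|A\|_{L^2}\bigr),
\]
with \(C'\) depending on \(g\) and \(k\). Hence \(T\) has closed range and finite-dimensional kernel. The same holds for each metric on the line segment from \(g\) to the Euclidean metric. The corresponding operators form a norm-continuous path, because their coefficients vary smoothly and are fixed outside a compact set. So we may compute the index for the Euclidean metric, where \(T\) is Witten's harmonic oscillator~\cite{Witten}.

The formal adjoint of \(T\) is \(T^*A=DA-kAx\), acting on odd sections. If \(A\) has degree \(p\), then \(\sum_jE_jAE_j=(-1)^{p+1}(n-2p)A\). Thus \(T^*T\) for even \(p\), and \(TT^*\) for odd \(p\), act in degree \(p\) as
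\[
-\Delta+k^2|x|^2-kn+2kp .
\]
The Hermite functions diagonalize \(-\Delta+k^2|x|^2\) on \(L^2(\R^n)\). The lowest eigenvalue is \(kn\), and it is simple, with eigenfunction \(e^{-k|x|^2/2}\). It follows that \(T^*\) has no nonzero distributional solution in \(L^2\), and that \(\ker T\) is spanned by the scalar \(e^{-k|x|^2/2}\). The index is therefore one.
\end{proof}

\subsection{The step potential}

Fix \(\varepsilon\in(0,1)\), and let \(\eta_a\) and \(V\) be as in Proposition~\ref{prop:normals}. For \(\lambda\geq2\), define
\[
\Phi=\sum_a\one_{\Omega_a}\eta_a,\qquad
X=\sum_a\one_{\Omega_a}\nu_a,\qquad
\Psi=\lambda\Phi+Vx .
\]
Since \(\Phi\) is bounded and \(V\) is a positive constant outside a compact set, Proposition~\ref{prop:existence} applies to \(\Psi\).

\begin{proposition}\label{prop:estimate}
If \(\lambda\) is large enough, depending on \(\varepsilon\), then every \(A\in\mathcal H\) satisfies
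\begin{multline}\label{eq:estimate}
\int_P|\nabla A|^2+\sum_a\int_{F_a}|c(\nu_a)A-A\eta_a|^2+\int_{\R^n\setminus P}|A|^2\\
\leq\int_{\R^n}|DA+A\Psi|^2+C\varepsilon\int_PW|A|^2,
\end{multline}
with \(C\) independent of \(\varepsilon\) and \(\lambda\).
\end{proposition}

\begin{proof}
By the trace theorem and Lemma~\ref{lem:hardy}, both sides are continuous on \(\mathcal H\). So we may assume that \(A\) is smooth and compactly supported. Put
\[
\widetilde\nabla_YA=\nabla_YA+\lambda\langle X,Y\rangle_gA .
\]
Then \(|\widetilde\nabla A|^2=|\nabla A|^2+2\lambda\langle\nabla_XA,A\rangle+\lambda^2|X|_g^2|A|^2\). Expanding \(|DA+A\Psi|^2\) and using \eqref{eq:lichnerowicz}, we obtain
\begin{align*}
\int_{\R^n}|DA+A\Psi|^2
={}&\int_{\R^n}|\widetilde\nabla A|^2
+\int_{\R^n}\Bigl(\frac14R_g+|\Psi|^2-\lambda^2|X|_g^2\Bigr)|A|^2\\
&+2\int_{\R^n}\langle DA,A(Vx)\rangle\\
&+2\lambda\sum_a\int_{\Omega_a}\bigl(\langle DA,A\eta_a\rangle-\langle\nabla_{\nu_a}A,A\rangle\bigr).
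\end{align*}
No derivative has fallen on the discontinuous fields \(\Phi\) and \(X\).

Let \(\mu=\sum_a\one_{\Omega_a}\). Summing Proposition~\ref{prop:normals}(i) over the pairs of half-spaces containing a given point gives \(|\Phi|\geq|X|_g\). By (ii), \(\langle\Phi,x\rangle\geq\delta\mu\). Hence
\[
|\Psi|^2-\lambda^2|X|_g^2\geq2\lambda V\langle\Phi,x\rangle\geq2\lambda\delta V\mu .
\]
Now apply Lemma~\ref{lem:parts} to the last two terms of the identity. By (ii), the terms \(\lambda(H_a-\|d\eta_a\|)\one_{\Omega_a}\) add up to at least \(-\lambda\delta V\mu\). We arrive at
\[
\int_{\R^n}|DA+A\Psi|^2\geq\int_{\R^n}|\widetilde\nabla A|^2
+\frac\lambda2\sum_a\int_{\partial\Omega_a}|c(\nu_a)A-A\eta_a|^2+\int_{\R^n}Q|A|^2,
\]
where
\[
Q=\frac14R_g-\|d(Vx)\|+\lambda\delta V\mu .
\]
On \(P^\circ\) we have \(\widetilde\nabla=\nabla\), and \(Q\geq-C\varepsilon W\) by (iii) and the assumption \(R_g\geq0\). Outside \(P\) we have \(\mu\geq1\). The functions \(R_g\) and \(\|d(Vx)\|\) are bounded and \(\inf V>0\), so \(Q\geq1\) outside \(P\) once \(\lambda\) is large. Since \(F_a\subset\partial\Omega_a\) and \(\lambda\geq2\), this proves \eqref{eq:estimate}.
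\end{proof}

\subsection{The parallel limit and rigidity}

It remains to let \(\varepsilon\) tend to zero.

\begin{proposition}\label{prop:parallel}
There is a nonzero map \(A:P\to\Cl^{\mathrm{ev}}\), smooth up to the boundary, such that \(\nabla A=0\) and, for every \(a\),
\begin{equation}\label{eq:boundary}
c(\nu_a)A=AN_a\qquad\text{on }F_a .
\end{equation}
\end{proposition}

\begin{proof}
For each \(\varepsilon\), write \(\eta_a^\varepsilon\) for the maps of Proposition~\ref{prop:normals}, and fix \(\lambda\) as in Proposition~\ref{prop:estimate}. Proposition~\ref{prop:existence} provides a nonzero \(A_\varepsilon\in\mathcal H\) with \(DA_\varepsilon+A_\varepsilon\Psi=0\). If \(A_\varepsilon\) vanished on \(P\), then \eqref{eq:estimate} would force it to vanish everywhere. So we can normalize \(\int_P|A_\varepsilon|^2=1\). By \eqref{eq:estimate} and Lemma~\ref{lem:hardy}, applied to the components of \(A_\varepsilon\),
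\[
\int_P|\nabla A_\varepsilon|^2+\sum_a\int_{F_a}|c(\nu_a)A_\varepsilon-A_\varepsilon\eta_a^\varepsilon|^2
\leq C\varepsilon\Bigl(1+\int_P|\nabla A_\varepsilon|^2\Bigr).
\]
Hence the left side tends to zero with \(\varepsilon\).

In particular, \(A_\varepsilon\) is bounded in \(W^{1,2}(P)\) for small \(\varepsilon\), and converges in \(L^2(P)\) to some \(A\) along a sequence \(\varepsilon\to0\). Since \(dA_\varepsilon=\nabla A_\varepsilon-\theta A_\varepsilon\), the convergence holds in \(W^{1,2}(P)\). Thus \(\int_P|A|^2=1\), \(\nabla A=0\), and the traces converge in \(L^2(F_a)\). By Proposition~\ref{prop:normals}(iii), the unit vectors \(\eta_a^\varepsilon\) converge to \(N_a\) almost everywhere on \(F_a\). So \eqref{eq:boundary} holds almost everywhere.

Finally, \(dA=-\theta A\) implies by induction that \(A\in W^{j,2}(P)\) for all \(j\). Hence \(A\) is smooth up to the boundary, and \eqref{eq:boundary} holds at every point of \(F_a\).
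\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take \(A\) from Proposition~\ref{prop:parallel}. We first show that it is invertible. Let \(*\) be the anti-automorphism of \(\Cl\) with \(v^*=-v\) for \(v\in\R^n\). Since \(\theta^*=-\theta\) and \(dA=-\theta A\), the even element \(A^*A\) is constant on \(P\). Its scalar part is \(|A|^2\), which is therefore a positive constant. Applying \(*\) to \eqref{eq:boundary} gives \(A^*c(\nu_a)=N_aA^*\) on \(F_a\), whence
\[
N_aA^*A=A^*c(\nu_a)A=A^*AN_a .
\]
The \(N_a\) span \(\R^n\), because \(P\) is bounded. So \(A^*A\) commutes with every \(E_j\). An even monomial anticommutes with \(E_j\) if it contains \(E_j\), and commutes with \(E_j\) otherwise. It follows that \(A^*A\) is a scalar. Thus \(A^*A=|A|^2>0\), and \(A\) is invertible at every point.

As \(A\) is parallel, the curvature of \(\nabla\) annihilates it:
\[
\sum_{i<j}\langle\operatorname{Rm}_g(Y,Y')e_i,e_j\rangle_g\,E_iE_jA=0
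\]
for all tangent vectors \(Y,Y'\). Cancelling \(A\) and using the linear independence of the \(E_iE_j\), we find that \(g\) is flat on \(P\).

Differentiating \eqref{eq:boundary} in a direction \(Y\) tangent to \(F_a\) gives \(c(\nabla^g_Y\nu_a)A=0\). Hence \(\nabla_Y^g\nu_a=0\), that is, the second fundamental form of \(F_a\) vanishes.

At a point of \(F_a\cap F_b\), we have \(c(\nu_a)=AN_aA^{-1}\) and \(c(\nu_b)=AN_bA^{-1}\). Taking the anticommutator of these two elements gives \(-2\langle\nu_a,\nu_b\rangle_g=-2\langle N_a,N_b\rangle\), which is the last assertion.
\end{proof}

\end{document}
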